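\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{exa}[thm]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mm}{{\mathcal M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\oM}{\overline{M}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\om}{\overline{m}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The least number of minimal geodesics]
{Three-dimensional tori have at least 27 minimal geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A geodesic is minimal if its lifts to the universal covering realize the distance between any two of their points. Bangert showed that a Riemannian three-torus has at least $3$ minimal geodesics, and Ammann and L\"oh raised the bound to $15$. We prove that there are at least $27$, and we construct a smooth metric with exactly $27$. More generally, every closed orientable manifold of dimension at least three with fundamental group $\Z^b$, $b\ge2$, has a metric with exactly $4b^2-3b$ minimal geodesics. For $b\le4$ no closed Riemannian manifold with first Betti number $b$ has fewer.
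\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We first fix the setting and the terminology. Throughout, $M$ is a closed, connected manifold with a $C^\infty$ Riemannian metric, and $b$ is its first Betti number. Geodesics have unit speed and are defined on $\R$, unless we call them segments. A geodesic in a covering of $M$ is {\em minimal} if $d(c(s),c(t))=|s-t|$ for all $s,t$. A geodesic in $M$ is minimal if its lifts to the universal covering are. When we count geodesics, we identify those that differ by a change of parameter $t\mapsto\pm t+t_0$.

How few minimal geodesics can a manifold have? By the work of Morse \cite{Mo} and Hedlund \cite{He}, an orientable surface of positive genus has uncountably many. Hedlund also found metrics on the three-torus with only three closed minimal geodesics. Bangert \cite{Ba} proved that there are always at least $b$ minimal geodesics. Ammann and L\"oh \cite{AL} obtained a bound quadratic in $b$, which equals $15$ for the three-torus. These results leave the following problem open.

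\begin{prob}\label{main_prob}
Can a manifold with $b\ge2$ have only finitely many minimal geodesics? What is the least possible number of minimal geodesics on a three-torus?
\end{prob}

We answer both questions.

\begin{thm}\label{main_thm}
Every Riemannian three-torus has at least $27$ minimal geodesics. There is a Riemannian three-torus with exactly $27$.
\end{thm}

This is the case $b=3$ of a more general statement.

\begin{thm}\label{general_thm}
Let $b\ge2$.
\begin{itemize}
\item[(a)] A closed Riemannian manifold with first Betti number $b$ has at least $4b^2-3b$ minimal geodesics if $b\le4$, and at least $2b^2+3b+1$ if $b\ge5$.
\item[(b)] Every closed orientable manifold of dimension at least three with fundamental group $\Z^b$ carries a metric with exactly $4b^2-3b$ minimal geodesics.
\end{itemize}
\end{thm}

Thus the least number is $10$, $27$, $52$ for $b=2,3,4$. For $b\ge5$ it is finite and of order $b^2$; we do not determine its exact value.

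\medskip

The earlier bounds are read off from the unit ball of the stable norm. Bangert attaches minimal geodesics to its exposed points \cite{Ba}. Ammann and L\"oh add geodesics attached to its edges, and they show that their estimate is optimal for the geodesics they call homologically non-homoclinic \cite{AL}. Proposition~\ref{edge_prop} below is a version of their argument. The additional geodesics in our count are of homoclinic type. Homoclinic and heteroclinic minimizers have been found under various hypotheses by Bolotin and Rabinowitz \cite{BR}, Contreras and Paternain \cite{CP}, and Contreras and Mazzucchelli \cite{CM}. To our knowledge, no metric with $b\ge2$ and finitely many minimal geodesics was known.

Our proof rests on an idea that Bangert and Gutkin used to show that nonflat two-tori are insecure \cite{BG}. They join a point to the translates of another point along a closed minimal geodesic. Their key lemma says that the resulting minimal segments stay near closed minimal geodesics for all but a bounded amount of time. We prove a lemma of this kind in any dimension, when there are finitely many minimal geodesics, and we keep a record of what happens during the remaining time. The record is a closed walk in a finite graph. The walks must account for the shape of the stable ball near a vertex, and this bounds the size of the graph from below. See sections~\ref{key} and~\ref{count}. The same description tells us how to build a metric for which the graph is as small as possible. See section~\ref{sharp}.

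Several tools come from Aubry--Mather theory. We use invariant measures as in \cite{Mat}, and strict subsolutions as in \cite{FS}. The use of differences of subsolutions to study faces follows \cite{Mas}. Making prescribed curves minimizing is an idea of Ma\~n\'e \cite{Man}. We prove the elementary versions that we need.

\section{Stable norm, potentials, and excess}\label{general}

This section collects standard facts that hold for all metrics. Let $H=H_1(M;\R)$, and let $\Lambda\subset H$ be the lattice of integral classes. Let $\oM\to M$ be the covering with deck group $\Lambda$. We write its action as $x\mapsto x+m$, and its distance as $d$. The {\em stable norm} is the norm on $H$ such that
$$
\|m\|=\lim_{N\to\infty}d(x,x+Nm)/N\qquad(m\in\Lambda).
$$
It satisfies $d(x,x+m)\ge\|m\|$. Let $B\subset H$ be its unit ball, and let $B^*\subset H^*$ be the dual ball. We fix a smooth map $J:\oM\to H$ with $J(x+m)=J(x)+m$.

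Let $\mm$ be the set of unit tangent vectors of those geodesics in $M$ whose lifts to $\oM$ are minimal. It is a compact subset of the unit tangent bundle $SM$, invariant under the geodesic flow. These geodesics are minimal in the sense of section~\ref{intro}. Each of them gives two orbits in $\mm$, one for each orientation. From now on {\em orbit} means an orbit in $\mm$. We use one letter for an orbit, the corresponding geodesic, and a lift of that geodesic to $\oM$.

A periodic orbit $\ga$ of period $\ell$ has {\em direction} $\rho(\ga)=[\ga]/\ell\in H$. By minimality, $\|\rho(\ga)\|=1$.

\begin{defin}\label{pot_def}
A {\em potential} of class $\theta\in H^*$ is a $1$-Lipschitz function $u:\oM\to\R$ such that $u(x+m)=u(x)+\theta(m)$. The {\em $u$-excess} of a unit speed curve $c:[s,t]\to\oM$ is
$$
t-s-u(c(t))+u(c(s)).
$$
\end{defin}

Excess is nonnegative, additive under concatenation, and invariant under $\Lambda$. Hence every orbit has a total $u$-excess in $[0,\infty]$. Averages of potentials are potentials.

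\begin{lem}\label{pot_lem}
Every $\theta\in B^*$ is the class of a potential. If $u$ is such a potential, then the following statements hold.
\begin{itemize}
\item[(a)] A periodic orbit $\ga$ has zero $u$-excess if $\theta(\rho(\ga))=1$, and infinite $u$-excess otherwise.
\item[(b)] If an orbit has finite $u$-excess, then its forward and backward limit sets consist of orbits of zero $u$-excess.
\end{itemize}
\end{lem}

\begin{proof}
Fix $x_0\in\oM$ and set $u(x)=\sup_{m\in\Lambda}[\theta(m)-d(x,x_0+m)]$. The supremum is finite because $d(x_0,x_0+m)\ge\|m\|\ge\theta(m)$, and $u$ is a potential. The excess of one period of $\ga$ is $\ell(1-\theta(\rho(\ga)))$, which gives (a). The excess of a geodesic segment of length one depends continuously on its initial vector. Along an orbit of finite excess it tends to zero at both ends, which gives (b).
\end{proof}

\section{Outline of the proof}\label{idea}

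Suppose that there are finitely many minimal geodesics. Then $B$ is a polytope, and each vertex $v$ is the direction of a periodic orbit $\ga$. We look at minimal segments from $\ga(-N)$ to $\ga'(N)$ as $N\to\infty$, for two choices of $\ga'$.

First let $\ga'$ be a periodic orbit whose direction is a vertex adjacent to $v$. The segments start along $\ga$ and have to leave it. In the limit we obtain one orbit for each edge at $v$.

Next let $\ga'=\ga+m$, where $m\in\Lambda$. Now the segments break up into finitely many excursions, separated by long stays near orbits of direction $v$. The excursions have to produce the displacement $m$, at a cost dictated by the shape of $B$ near $v$. In the simplest case this forces one homoclinic orbit for each edge at $v$.

For $b=3$ the most economical polytope is the octahedron. Each of its six vertices contributes $1+4+4$ orbits. This makes $54$ orbits, that is, $27$ geodesics.

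\begin{exa}
The following informal picture explains the construction of section~\ref{sharp}. In Hedlund's metrics the three-torus contains three disjoint tunnels, in the classes $e_1,e_2,e_3$, and travel outside them is expensive. To pass from a lift of the first tunnel to its translate by $ke_2$, a minimizer spends about $k$ turns in the second tunnel. Different values of $k$ give different minimal geodesics.

We add a homoclinic geodesic to the first tunnel that produces the displacement $e_2$ at exactly the cost of one turn in the second tunnel. Using it $k$ times, at widely separated places, is cheaper than a detour through the second tunnel. Moreover, the cost can always be lowered by increasing the separation. Hence no complete minimal geodesic makes more than one excursion, and only finitely many minimal geodesics remain.
\end{exa}

\section{Minimal geodesics at a vertex of the stable ball}\label{vertex}

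In sections~\ref{vertex}--\ref{count} we assume that $b\ge2$ and that $\mm$ consists of finitely many orbits.

\begin{prop}\label{poly_prop}
The following statements hold.
\begin{itemize}
\item[(a)] Every nonempty, compact, invariant subset of $\mm$ contains a periodic orbit.
\item[(b)] The ball $B$ is the convex hull of the directions of the periodic orbits. In particular, it is a polytope.
\item[(c)] There is $K$ such that $d(x,y)\le\|J(y)-J(x)\|+K$ for all $x,y\in\oM$.
\end{itemize}
\end{prop}

\begin{proof}
A nonperiodic orbit is the disjoint union of infinitely many time translates of one arc. Hence it is a null set for every invariant probability measure. Thus all such measures on $\mm$ are carried by the periodic orbits. This implies (a).

Let $m\in\Lambda\setminus\{0\}$. Consider the uniform probability measure on the velocity curve of a minimal segment from $x$ to $x+Nm$. A weak limit of these measures, as $N\to\infty$, is invariant and is carried by $\mm$. The integral of $dJ$ against it is $m/\|m\|$. The integral of $dJ$ against the uniform measure on a periodic orbit $\ga$ is $\rho(\ga)$. Since the points $m/\|m\|$ are dense in $\partial B$, claim (b) follows.

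For (c), write $J(y)-J(x)=\sum t_i\rho(\ga_i)$ with $t_i\ge0$ and $\sum t_i=\|J(y)-J(x)\|$. Starting near $x$, follow a lift of each $\ga_i$ in turn for time $t_i$, and join consecutive pieces by paths of bounded length. The resulting curve ends within a bounded distance of $y$.
\end{proof}

Claim (c) holds for all metrics by a theorem of Burago \cite{Bu}, but we need only this simple case.

For an orbit $\si$ let $R(\si)$ be the set of directions of the periodic orbits in its closure. It is nonempty by (a). For a vertex $v$ of $B$ let $A_v$ be the union of the orbits with $R(\si)=\{v\}$. The sets $A_v$ are nonempty, compact, invariant, and pairwise disjoint. We denote by $\deg v$ the number of edges of $B$ at $v$.

Fix a vertex $v$. The set $v^*=\{\theta\in B^*:\theta(v)=1\}$ is a polytope of dimension $b-1$ with $\deg v$ facets. Call an orbit {\em tight} if it has zero excess for every potential with class in $v^*$. For each orbit that is not tight, choose a potential with class in $v^*$ for which it has positive excess. Choose also a potential with class in the relative interior of $v^*$. Let $u_0$ be the average of all these potentials, and let $\theta_0$ be its class.

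An orbit is tight if and only if it has zero $u_0$-excess. The class $\theta_0$ lies in the relative interior of $v^*$, so $v$ is the only point of $B$ where $\theta_0=1$. By Lemma~\ref{pot_lem}, every orbit of finite $u_0$-excess lies in $A_v$, and its limit sets consist of tight orbits.

\begin{defin}\label{graph_def}
The directed graph $\Gamma_v$ is defined as follows. Its {\em nodes} are the connected components of the compact set formed by the tight orbits. Its {\em arrows} are the orbits $\si$ whose $u_0$-excess $\kappa(\si)$ is positive and finite. An arrow goes from the node containing its backward limit set to the node containing its forward limit set.
\end{defin}

Each node is a union of orbits, so $\Gamma_v$ is finite. We will now label the arrows by elements of $H/\R v$. Denote the image of $m\in H$ in this quotient by $\om$. Since $\R v$ is a rational line, the image $\overline\Lambda$ of $\Lambda$ is a lattice.

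Choose $\theta_1,\dots,\theta_{b-1}\in v^*$ such that the $\theta_k-\theta_0$ form a basis of $(H/\R v)^*$. Choose potentials $u_k$ of class $\theta_k$. Define $W:\oM\to H/\R v$ by
$$
(\theta_k-\theta_0)(W(x))=u_k(x)-u_0(x),\qquad 1\le k\le b-1 .
$$
Then $W(x+m)=W(x)+\om$. Hence $W$ induces a continuous map $\overline W$ from $M$ to the torus $(H/\R v)/\overline\Lambda$. We regard functions on $M$ as functions on $SM$.

The map $W$ is constant along lifts of tight orbits. Thus $\overline W$ takes finitely many values on a node, and so it is constant there. It follows that for every arrow $\si$ the limit
$$
m(\si)=\lim_{t\to\infty}\bigl[W(\si(t))-W(\si(-t))\bigr]
$$
exists. For $\xi\in H/\R v$ set
$$
h(\xi)=\max_{\theta\in v^*}(\theta-\theta_0)(\xi).
$$
The set $Q=\{h\le1\}$ is the polar of $v^*-\theta_0$. Hence it is a polytope of dimension $b-1$ with $\deg v$ vertices.

A {\em circulation} assigns weights $a_\si\ge0$ to the arrows so that at each node the incoming and the outgoing weights have equal sums. A closed walk gives a circulation.

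\begin{lem}\label{circ_lem}
Every circulation satisfies $h\bigl(\sum a_\si m(\si)\bigr)\le\sum a_\si\kappa(\si)$.
\end{lem}

\begin{proof}
Let $u$ be a potential of class $\theta\in v^*$. The function $\varphi=u-u_0-(\theta-\theta_0)\circ W$ is continuous and $\Lambda$-invariant. It is constant along tight orbits, hence on nodes. The $u$-excess of an arrow $\si$ from $Z$ to $Z'$ equals
$$
\kappa(\si)-(\theta-\theta_0)(m(\si))-\varphi(Z')+\varphi(Z),
$$
and it is nonnegative. Multiply by $a_\si$ and add. The terms with $\varphi$ cancel. Now maximize over $\theta$.
\end{proof}

\section{The key lemma}\label{key}

We keep the notation of section~\ref{vertex}. The next statement, our Key Lemma, is an approximate converse of Lemma~\ref{circ_lem}.

\begin{lem}\label{key_lem}
Let $\ga$ be a periodic orbit of direction $v$, and let $m\in\Lambda$. Then $\Gamma_v$ contains a closed walk $\si_1,\dots,\si_r$, based at the node of $\ga$, such that
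$$
\sum_j m(\si_j)=\om,\qquad\sum_j\kappa(\si_j)\le h(\om)+K .
$$
\end{lem}

We need a preliminary lemma on long minimal segments. It will be used again in section~\ref{count}.

\begin{lem}\label{limit_lem}
Let $u$ be a potential, and let $\ga,\ga'$ be lifts of periodic orbits of zero $u$-excess. For large $N$ let $c_N:[0,L_N]\to\oM$ be a minimal segment from $\ga(-N)$ to $\ga'(N)$. Then the following statements hold as $N\to\infty$.
\begin{itemize}
\item[(a)] The $u$-excess of $c_N$ converges to a number $e<\infty$.
\item[(b)] The angle between $\dot c_N(0)$ and $\dot\ga(-N)$ tends to zero. So does the angle between $\dot c_N(L_N)$ and $\dot\ga'(N)$.
\item[(c)] If $t_N\in[0,L_N]$, then every accumulation point of $\dot c_N(t_N)$ in $SM$ lies on an orbit of $u$-excess at most $e$.
\end{itemize}
\end{lem}

\begin{proof}
Set $f(N)=L_N-2N$. By the triangle inequality, $f$ is nonincreasing. The excess of $c_N$ is $f(N)+u(\ga(0))-u(\ga'(0))$, and it is nonnegative. Hence $f$ has a finite limit $f(\infty)$. This proves (a).

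Extend $c_N$ to a unit speed curve $\hat c_N:\R\to\oM$, using $\ga$ before time $0$ and $\ga'$ after time $L_N$. This does not change the excess. For $N'>N$ the arc of $\hat c_N$ from $\ga(-N')$ to $\ga'(N')$ has length $2N'+f(N)$. The distance between its endpoints is at least $2N'+f(\infty)$. Therefore the length of every arc of $\hat c_N$ exceeds the distance between its endpoints by at most $f(N)-f(\infty)$, which tends to zero.

Let $t_N\in\R$ be arbitrary. After translation by $\Lambda$, any subsequence of the curves $\hat c_N(t_N+\cdot)$ has a further subsequence converging locally uniformly. By the preceding estimate, the limit is a minimal geodesic $c$. Its excess is at most $e$. Each one-sided velocity of $\hat c_N$ at $t_N$ is tangent to a geodesic segment of length one contained in $\hat c_N$. Uniform convergence of geodesic segments implies convergence of their velocities. Hence both one-sided velocities converge to $\dot c(0)$. This proves (c). Taking $t_N=0$ and $t_N=L_N$, we obtain (b).
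\end{proof}

\begin{proof}[Proof of Lemma~\ref{key_lem}]
Apply Lemma~\ref{limit_lem} with $u=u_0$ and $\ga'=\ga+m$. Let $N$ run through the multiples of the period of $\ga$. By Proposition~\ref{poly_prop}(c), the excess of $c_N$ is at most
$$
\|2Nv+m\|-2N-\theta_0(m)+K .
$$
The quantity $\|2Nv+m\|-2N=\max_{\theta\in B^*}[\theta(m)+2N(\theta(v)-1)]$ tends to $\max_{\theta\in v^*}\theta(m)$. Hence
\begin{equation}\label{e_eq}
e\le h(\om)+K .
\end{equation}

Choose open neighborhoods $U_Z\subset SM$ of the nodes $Z$, with disjoint closures. Take them so small that $\overline W(U_Z)$ lies in an embedded ball centered at the point $\overline W(Z)$. Let $U$ be their union, and set
$$
S_N=\{t\in[0,L_N]:\dot c_N(t)\notin U\}.
$$
We will show that $S_N$ is covered by a bounded number of intervals of bounded length.

An arrow spends a bounded time outside $U$. Hence there are $T,\kappa_0>0$ with the following property: if $\si$ is an arrow and $\dot\si(0)\notin U$, then $\si|_{[-T,T]}$ has excess greater than $\kappa_0$. Let $t_N\in S_N$. By Lemma~\ref{limit_lem}(b), both $t_N$ and $L_N-t_N$ tend to infinity. By Lemma~\ref{limit_lem}(c), the accumulation points of $\dot c_N(t_N)$ lie on arrows, outside $U$. Therefore, for large $N$ and all $t\in S_N$, the excess of $c_N$ on $[t-T,t+T]$ is greater than $\kappa_0$. The total excess is bounded, so the assertion follows.

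Passing to a subsequence and merging intervals that remain at a bounded distance from each other, we find times $t_N^1<\dots<t_N^r$ in $S_N$ with these properties:
\begin{itemize}
\item[(i)] $t_N^1$, $L_N-t_N^r$, and the differences $t_N^{j+1}-t_N^j$ tend to infinity;
\item[(ii)] $S_N$ stays within a bounded distance of $\{t_N^1,\dots,t_N^r\}$;
\item[(iii)] $\dot c_N(t_N^j)$ converges to the vector $\dot\si_j(0)$ on an arrow $\si_j$.
\end{itemize}
We allow $r=0$. Fix a large $T'$, and remove the intervals $[t_N^j-T',t_N^j+T']$ from $[0,L_N]$. On each remaining interval $\dot c_N$ stays in a single set $U_Z$. For the first and the last interval, $Z$ is the node of $\ga$. Hence $\si_1,\dots,\si_r$ is a closed walk based at that node. By additivity of excess, $\sum\kappa(\si_j)\le e$. Together with \eqref{e_eq}, this gives the required inequality.

The total increment of $W$ along $c_N$ is $\om$, since $W$ is constant along $\ga$. Let first $N\to\infty$ and then $T'\to\infty$. The increment over the $j$-th removed interval tends to $m(\si_j)$. On a remaining interval the path $\overline W\circ c_N$ stays in an embedded ball, and its endpoints tend to the center. Thus the increment of $W$ over that interval tends to zero. Hence $\om=\sum m(\si_j)$.
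\end{proof}

\section{Three-tori have at least 27 minimal geodesics}\label{count}

We count first the orbits inside the sets $A_v$, and then those outside.

\begin{prop}\label{vertex_prop}
The set $A_v$ contains at least $\min\{\deg v+1,\,b+3\}$ orbits.
\end{prop}

\begin{proof}
Let $\ga$ be a periodic orbit of direction $v$. Let $\Gamma\subset\Gamma_v$ be the union of the closed walks based at the node of $\ga$. It is a connected graph, say with $p$ nodes and $q$ arrows. The set $A_v$ contains at least $p+q$ orbits.

Let $P$ be the polytope of the circulations on $\Gamma$ with $\sum a_\si\kappa(\si)=1$. The cycle space of $\Gamma$ has dimension $q-p+1$, so $\dim P\le q-p$. By Lemma~\ref{circ_lem}, the linear map $a\mapsto\sum a_\si m(\si)$ sends $P$ into $Q$.

We claim that the image is all of $Q$. Let $m\in\Lambda$ with $\om\ne0$, and apply Lemma~\ref{key_lem} to $km$, where $k\ge1$ is an integer. We find that the image contains a point $k\om/s_k$ with $kh(\om)\le s_k\le kh(\om)+K$. The image is compact, so it contains $\om/h(\om)$. Such points are dense in $\partial Q$. Since the image is also convex, the claim follows.

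Therefore $q-p\ge b-1$. If $p\ge2$, this gives $p+q\ge b+3$. If $p=1$, then $P$ is a simplex with $q$ vertices. It maps onto a polytope with $\deg v$ vertices, so $p+q\ge1+\deg v$.
\end{proof}

\begin{prop}\label{edge_prop}
At least $\sum_v\deg v$ orbits lie outside $\bigcup_vA_v$.
\end{prop}

\begin{proof}
Let $E=[v,w]$ be an edge of $B$. Choose $\theta\in B^*$ with $B\cap\{\theta=1\}=E$, and a potential $u$ of class $\theta$. Apply Lemma~\ref{limit_lem} to periodic orbits $\ga,\ga'$ of directions $v,w$.

There are finitely many orbits. Hence $A_v$ has a compact neighborhood $U\subset SM$ that is disjoint from $A_w$ and contains no entire orbit other than those in $A_v$. For large $N$ the curve $\dot c_N$ starts in the interior of $U$ and ends outside $U$. Let $t_N$ be the first time when it meets $\partial U$. Since $\dot c_N(0)$ approaches the invariant set $A_v$, we have $t_N\to\infty$.

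Let $\si$ be the orbit through an accumulation point of $\dot c_N(t_N)$. It meets $\partial U$, so it does not lie in $A_v$. Its backward half lies in $U$, so its backward limit set lies in $A_v$. It has finite $u$-excess, so $R(\si)\subset E$ by Lemma~\ref{pot_lem}. Thus $R(\si)$ contains $v$ and at least one more point of $E$. In particular, $\si$ lies in none of the sets $A_{v'}$.

The backward limit set of $\si$ determines $v$, and then $R(\si)$ determines $E$. Hence distinct pairs $(v,E)$ give distinct orbits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general_thm}(a)]
We may assume that $\mm$ consists of finitely many orbits. By Propositions~\ref{vertex_prop} and~\ref{edge_prop}, the number of minimal geodesics is at least
\begin{equation}\label{count_eq}
\frac12\sum_v\bigl(\deg v+\min\{\deg v+1,\,b+3\}\bigr).
\end{equation}
The polytope $B$ is centrally symmetric. Let $2k$ be the number of its vertices, so that $k\ge b$.

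If $k=b$, then $B$ is a cross-polytope and $\deg v=2b-2$ for all $v$. The sum \eqref{count_eq} equals $4b^2-3b$ for $b\le4$, and $3b^2+b$ for $b\ge5$.

If $k>b$, we use $\deg v\ge b$. Then \eqref{count_eq} is at least $k(2b+1)\ge2b^2+3b+1$. This proves the claim for $b\ge5$. It also proves it for $b=2$ and $b=3$, since $15>10$ and $28>27$, and for $b=4$, $k\ge6$, since $54>52$.

There remains the case $b=4$, $k=5$. Up to a factor, the vertices $\pm v_1,\dots,\pm v_5$ satisfy one linear relation $\sum a_iv_i=0$. We arrange that $a_i\ge0$ and $\sum a_i=2$. Then $a_i<1$, because $v_i$ is a vertex. Linear functionals on $H$ correspond to the tuples $(x_1,\dots,x_5)$ with $\sum a_ix_i=0$. Hence $v_i$ and $\pm v_j$ span an edge whenever $|a_i\pm a_j|<2-a_i-a_j$. With the minus sign this always holds. With the plus sign it means $a_i+a_j<1$.

Thus $\deg v_i\ge5$, unless $a_i+a_j\ge1$ for all $j\ne i$. Suppose that two indices are exceptional, say $1$ and $2$. Then $a_1+a_3\ge1$ and $a_2+a_4\ge1$, so $a_5=0$. This gives $a_1=a_1+a_5\ge1$, which is false. Hence at least eight vertices have degree five or more, and \eqref{count_eq} is at least $(8\cdot11+2\cdot9)/2=53$.
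\end{proof}

\section{The number 27 is attained}\label{sharp}

Let $M$ be closed and orientable, with $\dim M=n\ge3$ and $\pi_1(M)=\Z^b$, $b\ge2$. Let $\tM$ be the universal covering. We denote by $e_1,\dots,e_b$ the standard basis of $\Z^b\subset\R^b$, and by $\|\cdot\|_1$ the $\ell^1$-norm. The letters $\al,\be$ stand for signs. We will first choose the curves, then make them minimal, and finally show that there are no other minimal geodesics.

Choose simple closed curves $\ga_i$ in the classes $e_i$, with disjoint closed tubular neighborhoods $(\R/\Z)\times D^{n-1}$. The coordinates $(t,y)$, $|y|\le1$, are defined on slightly larger tubes. Fix a lift $N_i=\R\times D^{n-1}\subset\tM$ of each tube, on which $e_i$ acts by $t\mapsto t+1$. Let $p_i\in N_i$ be the point $(0,0)$. On the tubes define the vector field
$$
X=\partial_t+y_1\partial_{y_1}-y_2\partial_{y_2}.
$$
Let $f_+$ and $f_-$ be the first and the second basis vectors of $\R^{n-1}$.

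We now describe two families of smooth curves $\la:\R\to\tM$, called {\em leaves}. Each leaf comes with a {\em model} $\Phi:\R\to\R^b$. This is a smooth curve with monotone coordinates and $\|\dot\Phi\|_1=1$. To each leaf we assign two numbers $a,a'\in(2,3)$, all of these numbers being distinct.

\medskip\noindent
{\em Heteroclinic leaves.} There is one for each $i<j$ and each pair of signs $\al,\be$. We require
$$
\begin{array}{ll}
\la(\tau)=(\al\tau,\,e^{\tau+a}f_\al)\in N_i&\text{for }\tau\le-a,\\[2pt]
\la(\tau)=(\be\tau,\,e^{a'-\tau}f_{-\be})\in N_j&\text{for }\tau\ge a'.
\end{array}
$$
The model satisfies $\Phi(\tau)=\al\tau e_i$ for $\tau\le-1$ and $\Phi(\tau)=\be\tau e_j$ for $\tau\ge1$.

\medskip\noindent
{\em Homoclinic leaves.} There is one for each ordered pair $i\ne j$ and each sign $\be$. We require
$$
\begin{array}{ll}
\la(\tau)=(\tau,\,e^{\tau+a}f_+)\in N_i&\text{for }\tau\le-a,\\[2pt]
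\la(\tau)=(\tau-1,\,e^{a'-\tau}f_-)+\be e_j\in N_i+\be e_j&\text{for }\tau\ge a'.
\end{array}
$$
The model satisfies $\Phi(\tau)=\tau e_i$ for $\tau\le-1$ and $\Phi(\tau)=(\tau-1)e_i+\be e_j$ for $\tau\ge1$.

\medskip

In both cases a model exists, because $\|\Phi(1)-\Phi(-1)\|_1=2$. The prescribed tails are integral curves of $\pm X$. Their projections to $M$ are disjoint, since they meet the boundaries of the tubes at distinct points. We continue the tails slightly beyond the tubes, and join the two tails of each leaf by a regular arc that avoids all lifts of the tubes. Since $n\ge3$, this is possible, and by general position the projected leaves can be made injective and pairwise disjoint.

Let $\cL\subset M$ be the union of the $\ga_i$ and the projected leaves. It is compact, and it consists of
$$
b+2b(b-1)+2b(b-1)=4b^2-3b
$$
curves.

\begin{lem}\label{metric_lem}
There are a metric on $M$ and a smooth map $F:\tM\to\R^b$, with $F(x+m)=F(x)+m$, such that the following statements hold.
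\begin{itemize}
\item[(a)] $F=te_i$ along the core of $N_i$, and $F\circ\la=\Phi$ for each leaf. These curves have unit speed.
\item[(b)] Every unit tangent vector $\xi$ satisfies $\|dF(\xi)\|_1\le1$. Equality holds if and only if $\xi$ is tangent to one of the curves in $\cL$.
\end{itemize}
\end{lem}

\begin{proof}
Near $N_i$ set $F=te_i$. On a thin neighborhood of the arc $\la([-a,a'])$ choose a function $\tau$ with $\tau(\la(s))=s$. Near the ends of the arc we let $\tau$ be $\al t$, $\be t$, $t$, or $t+1$, as dictated by the formulas for the tails. Set $F=\Phi\circ\tau$ on this neighborhood. The two definitions agree on overlaps, because $a,a'>1$. By equivariance they define $F$ over a neighborhood of $\cL$.

On this neighborhood the forms $dt$ and $d\tau$ fit together into a $1$-form $\omega$, defined up to sign, and $\|dF(\xi)\|_1=|\omega(\xi)|$. Extend $\pm X$ from the tubes to a neighborhood of $\cL$, so that it is tangent to the leaves and $|\omega(X)|=1$. There choose a metric $g_0$ for which $X$ is a unit vector orthogonal to $\ker\omega$. Then $|\omega(\xi)|\le1$ for $g_0$-unit vectors, with equality only for $\xi=\pm X$.

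Using cutoff functions, extend $g_0$ to $M$ and extend $F$ equivariantly to $\tM$, without changing them over a smaller open neighborhood $O$ of $\cL$. Choose a smooth function $\psi\ge0$ on $M$ whose zero set is $\cL$. The metric $(1+C\psi)g_0$ satisfies (a), and it satisfies (b) over $O$, for every $C>0$. For large $C$ the strict inequality in (b) holds on the compact set $M\setminus O$ as well.
\end{proof}

We equip $M$ with this metric and set, for $x,y\in\tM$,
$$
\delta(x,y)=d(x,y)-\|F(y)-F(x)\|_1 .
$$
By Lemma~\ref{metric_lem}(b), $F$ is $1$-Lipschitz, so $\delta\ge0$. The function $\delta$ is symmetric, $\Z^b$-invariant, and $2$-Lipschitz in each variable. Since the models have monotone coordinates, the length of any arc of a leaf equals the $\ell^1$-norm of the increment of $F$. The same holds for the lifts of the $\ga_i$. Hence all curves in $\cL$ are minimal geodesics, and $\delta$ vanishes on pairs of points of a leaf. Following lifts of $\ga_1,\dots,\ga_b$ in turn, as in Proposition~\ref{poly_prop}(c), we see that $\delta$ is bounded by a constant $K$.

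\begin{lem}\label{cheap_lem}
Let $k,k'$ be integers tending to $+\infty$.
\begin{itemize}
\item[(a)] If $i\ne j$, then $\delta(p_i,\,p_j+k\al e_i+k'\be e_j)\to0$.
\item[(b)] If $m\in\Z^b$ and $m_j=0$, then $\delta(p_j,\,p_j+k\be e_j+m)\to0$.
\end{itemize}
\end{lem}

\begin{proof}
For $i<j$ the points $\la(-k)$ and $\la(k')$ of a heteroclinic leaf approach $p_i-k\al e_i$ and $p_j+k'\be e_j$. This gives (a) for $i<j$, and the case $i>j$ follows by symmetry of $\delta$. In the same way the homoclinic leaves give (b) for $m=\pm e_l$. For general $m\ne0$, write $m$ as a sum of $\|m\|_1$ vectors $\pm e_l$, and write $k$ as a sum of equally many large integers. The $\ell^1$-norms of the corresponding steps add up. Hence (b) follows from the triangle inequality. The case $m=0$ is trivial.
\end{proof}

\begin{prop}\label{no_other_prop}
Every minimal geodesic is one of the curves in $\cL$.
\end{prop}

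\begin{proof}
Suppose that a minimal geodesic $c:\R\to\tM$ does not project to one of these curves. Then it is nowhere tangent to them, so the function $\chi=1-\|dF(\dot c)\|_1$ is positive. For $s<t$ we have
\begin{equation}\label{chi_eq}
K\ge\delta(c(s),c(t))=\int_s^t\chi+\sum_{l=1}^b\left(\int_s^t|dF_l(\dot c)|-\Bigl|\int_s^tdF_l(\dot c)\Bigr|\right).
\end{equation}
Set $\eta=\int_{-1}^1\chi>0$, and fix $0<\ve<\eta/8$.

By \eqref{chi_eq}, $\chi$ is integrable. It is also uniformly continuous, so it tends to zero at both ends. Hence both limit sets of the projected orbit consist of vectors tangent to $\cL$, and each of them contains one of the periodic orbits $\pm\dot\ga_i$. Thus there are indices $i,j$, signs $\al,\be$, times $s_k\to-\infty$, $t_k\to+\infty$, and vectors $\mu_k,\nu_k\in\Z^b$ such that
$$
c(s_k+t)-\mu_k\to(\al t,0)\in N_i,\qquad c(t_k+t)-\nu_k\to(\be t,0)\in N_j,
$$
locally uniformly in $t$.

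Consider the function $\al F_i\circ c$ on $[s_k,t_k]$. Its positive variation tends to infinity with $k$. By \eqref{chi_eq}, the smaller of its positive and negative variations is at most $K/2$. Hence $\al(\nu_k-\mu_k)_i\to\infty$. Likewise, $\be(\nu_k-\mu_k)_j\to\infty$. In particular, $\al=\be$ if $i=j$.

Write $\nu_k-\mu_k=m^*+m$, where $m^*$ lies in the span of $e_i,e_j$, and $m_i=m_j=0$. Fix $k$ so large that the following conditions hold:
\begin{itemize}
\item[(i)] $s_k<-1$ and $t_k>1$;
\item[(ii)] the points $x=c(s_k)$ and $y=c(t_k)$ are within $\ve$ of $p_i+\mu_k$ and $p_j+\nu_k$, respectively;
\item[(iii)] $\delta(p_i,p_j+m^*)<\ve$.
\end{itemize}
Condition (iii) can be met by Lemma~\ref{cheap_lem}(a) if $i\ne j$, and it is automatic if $i=j$. By (ii) and (iii), $d(x,y-m)\le\|m^*\|_1+3\ve$. By (i), (ii), and \eqref{chi_eq}, we have $d(x,y)\ge\|m^*\|_1+\|m\|_1+\eta-2\ve$. Therefore
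\begin{equation}\label{save_eq}
d(x,y-m)\le d(x,y)-\|m\|_1-\eta+5\ve .
\end{equation}

We will recover the omitted displacement $m$ during a much later stay near $\ga_j$. By Lemma~\ref{cheap_lem}(b), there is an integer $T>0$ with $\delta(p_j,p_j+T\be e_j+m)<\ve$. Choose $l$ so large that $t_l>t_k$, and that the points $z=c(t_l)$ and $z'=c(t_l+T)$ are within $\ve$ of $p_j+\nu_l$ and $p_j+\nu_l+T\be e_j$. Then
\begin{equation}\label{spend_eq}
d(z-m,z')\le T+\|m\|_1+3\ve .
\end{equation}
Combining \eqref{save_eq} and \eqref{spend_eq}, we obtain
\begin{align*}
d(x,z')&\le d(x,y-m)+d(y-m,z-m)+d(z-m,z')\\
&\le d(x,y)+d(y,z)+T-\eta+8\ve .
\end{align*}
Since $c$ is minimal, $d(x,y)+d(y,z)+T=d(x,z')$. Hence $\eta\le8\ve$, contrary to the choice of $\ve$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{general_thm}(b) and~\ref{main_thm}]
The $4b^2-3b$ curves in $\cL$ are distinct minimal geodesics. By Proposition~\ref{no_other_prop}, there are no others. Theorem~\ref{main_thm} is the case $b=3$ of Theorem~\ref{general_thm}.
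\end{proof}

Our count also describes the extremal metrics on the three-torus.

\begin{corol}
Suppose that a Riemannian three-torus has exactly $27$ minimal geodesics. Then its stable ball is an octahedron. Exactly three of the minimal geodesics are closed, and each of these has exactly four minimal geodesics homoclinic to it.
\end{corol}

\begin{proof}
If $B$ had eight or more vertices, the sum \eqref{count_eq} would be at least $28$. Hence $B$ is an octahedron, and equality holds in Propositions~\ref{vertex_prop} and~\ref{edge_prop}. Thus each $A_v$ consists of five orbits. In the proof of Proposition~\ref{vertex_prop} we must then have $p=1$ and $q=4$, and the node is a single periodic orbit. The four arrows are homoclinic to it. Each of the remaining orbits has two directions in $R(\si)$, so it is neither periodic nor homoclinic to a periodic orbit.
\end{proof}

\end{document}
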